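\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\sha}{\mathbb{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathscr{Q}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Singular Radon transforms in UMD spaces]{Dyadic shifts and singular Radon transforms in UMD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
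\subjclass[2020]{42B20, 46B09, 46E40, 60G46}
\keywords{Hilbert transform along curves, UMD spaces, dyadic shifts, random dyadic lattices, decoupling, Fourier type.}

\begin{abstract}
We prove that the Hilbert transform along the parabola is bounded on $L^p(\R^2;X)$, $1<p<\infty$, for \emph{every} UMD space $X$. The same holds for translation invariant singular Radon transforms along polynomial maps and submanifolds of finite type, and for their maximal truncations. Earlier results required $X$ to be an interpolation space with a Hilbert endpoint. We represent the operator as an average of dyadic shifts and show that, up to a factor linear in the complexity, the norm of such a shift is bounded by the norm of a single convolution. That convolution is exponentially small in the complexity, by a smoothing estimate which holds in all spaces of nontrivial type.
\end{abstract}

\maketitle

\section{Introduction}

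A (translation invariant) \emph{singular Radon transform} in $\R^n$ is given by the truncated integrals
\[
T_{r,R}f(x)=\int_{r<|t|\le R} f(x-\gamma(t))K(t)\,dt,\qquad 0<r<R<\infty,
\]
where $\gamma$ maps $\R^m$ to $\R^n$ and the scalar kernel $K$ on $\R^m\setminus\{0\}$ has the following properties:
\begin{enumerate}
\item $|K(t)|\le |t|^{-m}$;
\item for some $\eta\in(0,1]$, $|K(t)-K(t')|\le |t-t'|^\eta|t|^{-m-\eta}$ whenever $|t-t'|\le|t|/2$;
\item $\int_{r<|t|\le R}K(t)\,dt=0$ for all $0<r<R$.
\end{enumerate}
The model case is the Hilbert transform along the parabola, where $\gamma(t)=(t,t^2)$ and $K(t)$ is a multiple of $1/t$. We say that $\gamma$ is of \emph{finite type} at $t$ if the vectors $\partial^\alpha\gamma(t)$, $|\alpha|\ge1$, span $\R^n$. For scalar functions the $L^p$ theory, for polynomial maps and for maps of finite type, is classical; see \cite{SW} and \cite[Chapter XI]{St}.

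Let now $f$ take values in a complex Banach space $X$. Burkholder \cite{Bu} and Bourgain \cite{B83} showed that the usual Hilbert transform is bounded on $L^p(\R;X)$, $1<p<\infty$, exactly when $X$ is a UMD space, that is, when martingale differences in $L^p(X)$ are unconditional. Figiel \cite{F} extended the sufficiency to all Calder\'on--Zygmund operators, and Hyt\"onen \cite{H07} proved a multiplier theorem in UMD spaces for anisotropic dilations.

It has remained a problem whether the UMD property also suffices for Hilbert transforms along curves; see the discussion in \cite{H07,HL}. The kernel is now a singular measure. The scalar proofs, such as the one in \cite{DR}, compensate for this by the decay of its Fourier transform, which they exploit through Plancherel's theorem.

Rubio de Francia, Ruiz and Torrea \cite{RRT} treated $X=\ell^q$, $1<q<\infty$. The most general results known to us are those of Hong and Liu \cite{HL}. They keep Plancherel's theorem at one endpoint and interpolate, and so they apply to spaces obtained by complex interpolation between a UMD space and a Hilbert space. UMD lattices and noncommutative $L^q$ spaces are of this kind. Whether all UMD spaces are is a question of Rubio de Francia \cite{R}, which our argument bypasses.

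Put $T^\sharp f(x)=\sup_{r<R}|T_{r,R}f(x)|_X$.

\begin{thm}\label{main}
Let $X$ be a UMD space and $1<p<\infty$. Then
\[
\|T^\sharp f\|_{L^p(\R^n)}\le C\|f\|_{L^p(\R^n;X)}
\]
in each of the following cases.
\begin{enumerate}
\item[(a)] $\gamma$ is a polynomial map of degree at most $D$. Here $C$ depends only on $X$, $p$, $m$, $\eta$ and $D$.
\item[(b)] $\gamma$ is smooth and of finite type at every $t\ne0$, and $\gamma_i(2t)=2^{a_i}\gamma_i(t)$ for some $a_1,\dots,a_n>0$.
\item[(c)] $\gamma$ is smooth near the closed unit ball and of finite type at $0$, and the supremum in $T^\sharp$ is restricted to $R\le1$.
\end{enumerate}
\end{thm}

Case (b) includes the curves $(|t|^{a_1}\operatorname{sgn}t,\dots,|t|^{a_n}\operatorname{sgn}t)$ with distinct real exponents. The assumption on $X$ cannot be weakened: by transference (Lemma \ref{transf}), the bound for the parabola implies the bound for the usual Hilbert transform. We do not treat the variable curves of \cite{CNSW}.

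We follow the scheme by which Hyt\"onen, P\'erez, Treil and Volberg \cite{HPTV}, building on \cite{H12,NTV}, proved the $A_2$ conjecture. They write the operator as an average of dyadic shifts over random lattices, with coefficients decaying exponentially in the complexity. Then they separate scales to bound each shift polynomially in the complexity. For a Radon transform the coefficients do not decay at all, so the decay must come from the shifts themselves. The proof has three components.

\begin{enumerate}
\item An estimate of dyadic shifts (Theorem \ref{shift}). After separation of scales we decouple the shift, as in \cite{HH}. For our shifts the decoupled operator is a single convolution, transferred to a product of tori.

\item A representation of a sum of dilated convolutions as an average of such shifts. It reduces an estimate over all scales to an estimate at one scale, at a cost linear in the complexity (Theorem \ref{multi}). The cruder of the two bounds in that theorem is in the spirit of the translation estimates of Bourgain \cite{B86} and Figiel \cite{F}.

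\item A smoothing estimate at one scale, valid in every space of nontrivial type (Theorem \ref{smooth}). We obtain a fixed gain from Bourgain's Hausdorff--Young inequality and iterate it over scales. Iteration of this kind was used by Lafforgue \cite{L} over non-Archimedean fields. Related estimates for averages in the real and integer Heisenberg groups, in uniformly convex spaces, are due to Oppenheim \cite{O} and de Laat and de la Salle \cite{LS}.
\end{enumerate}

Besides Theorem \ref{main}, the main new results are Theorems \ref{multi} and \ref{smooth}. As a by-product, in Section \ref{s:sphere} we extend an estimate of de la Salle \cite{S} for circular means on the sphere to all spaces of nontrivial type.

\section{Random dyadic lattices. Decoupling and transference}

\subsection{Notation}
We fix $p\in(1,\infty)$, write $\|f\|$ for the norm in $L^p(X)$, and put $\tau_hf=f(\cdot-h)$. For a finite measure $\mu$ on $\R^n$, $\|\mu\|_1$ is its total variation and $\|\mu\|_\op\le\|\mu\|_1$ is the norm of $f\mapsto\mu*f$ on $L^p(\R^n;X)$. Integrable functions are identified with measures. For a finitely supported sequence of measures $(\nu_j)_{j\in\Z}$ let
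\[
\cN(\nu_j)=\sup_{\|f\|\le1}\Bigl\|\sup_J\Bigl|\sum_{j\ge J}\nu_j*f\Bigr|_X\Bigr\|_{L^p}.
\]
This is a norm, and $\cN(\nu_j)\le\sum_j\|\nu_j\|_\op$.

Fix $a_1,\dots,a_n>0$ and let $\delta_jx=(2^{ja_1}x_1,\dots,2^{ja_n}x_n)$. The image of $\mu$ under $\delta_j$ is denoted by $\delta_j\mu$; note that $\|\delta_j\mu\|_\op=\|\mu\|_\op$. Through Section \ref{s:rep}, $X$ is a UMD space and constants depend only on $X$, $p$, $n$ and the $a_i$.

\subsection{Random dyadic lattices}
The random lattice on $\R$ consists of the intervals $2^k([0,1)+l)+\sum_{i<k}\om_i2^i$, $k,l\in\Z$, where the $\om_i$ are independent and uniform in $\{0,1\}$. We take an independent copy in each coordinate of $\R^n$ and denote the expectation by $\bE_\om$.

Let $M\ge1$ be an integer. The \emph{big boxes} of level $j$ are the products of lattice intervals of lengths $2^{\lfloor ja_i\rfloor+M}$, $1\le i\le n$. They form a partition $\cQ_j$. The \emph{small boxes} of level $j$ are defined with the lengths $2^{\lfloor ja_i\rfloor-M}$. Let $\E_j^+$ and $\E_j^-$ be the operators of averaging over the big and the small boxes, respectively. We need two facts, both immediate from the definitions.
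\begin{enumerate}
\item For fixed $j$, the two partitions are obtained from the standard ones ($\om=0$) by a common translation, uniformly distributed in a big box.
\item If $\ell=\lceil 2M/\min_i a_i\rceil$, then every big box of level $j-\ell$ lies in a small box of level $j$.
\end{enumerate}

\subsection{Decoupling and transference}
The following theorem goes back to McConnell \cite{M}; for this form see \cite{HH}.

\begin{thm}\label{dec}
Consider a refining sequence of partitions of $\R^n$ into boxes. For finitely many of these boxes $Q$ let $f_Q$ be an $X$-valued function supported on $Q$, with integral zero, and constant on the boxes of the next partition. Put
\[
F(x,\epsilon,y)=\sum_Q\epsilon_Q\1_Q(x)f_Q(y_Q),
\]
where $x\in\R^n$ carries Lebesgue measure, and $\epsilon_Q\in\{\pm1\}$, $y_Q\in Q$ are independent and uniformly distributed. Then $C^{-1}\|F\|\le\|\sum_Qf_Q\|\le C\|F\|$, where $C$ depends only on $X$ and $p$.
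\end{thm}

We also use Calder\'on's transference principle \cite{C}.

\begin{lm}\label{transf}
Let $\R^n$ act measurably on a $\sigma$-finite space $\Omega$ by measure preserving maps, and let $U(v)$ be the induced group of operators on $L^p(\Omega;X)$. Let $\mu_1,\dots,\mu_l$ be compactly supported finite measures with $\|\max_i|\mu_i*f|_X\|_{L^p}\le A\|f\|$ for all $f\in L^p(\R^n;X)$. Then
\[
\Bigl\|\max_i\Bigl|\int U(v)F\,d\mu_i(v)\Bigr|_X\Bigr\|_{L^p(\Omega)}\le A\|F\|.
\]
\end{lm}

\begin{proof}
Let the measures be supported in $\{|v|\le\rho_0\}$. For $z\in\Omega$ put $f_z(x)=\1_{\{|x|\le\rho\}}(U(-x)F)(z)$. If $|x|\le\rho-\rho_0$, then $\mu_i*f_z(x)=(U(-x)\int U(v)F\,d\mu_i(v))(z)$. Apply the hypothesis to $f_z$, integrate the $p$th powers in $z$, divide by $\rho^n$ and let $\rho\to\infty$.
\end{proof}

\section{Dyadic shifts. Reduction to one convolution}

\begin{df}
Let $\Phi^j\in L^1(\R^n)$, $j\in\Z$, be compactly supported functions with integral zero, only finitely many of them nonzero. Regard each $Q\in\cQ_j$ as a torus, with subtraction $\ominus$, and put
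\[
C_jf(x)=\int\Phi^j(v)f(x\ominus\delta_jv)\,dv,\qquad x\in Q\in\cQ_j .
\]
The \emph{dyadic shift} of complexity $M$ with symbols $\Phi^j$ is $\sha=\sum_j\sha_j$, where $\sha_j=\E_j^-C_j\E_j^-$. Its maximal truncation is $\sha^\sharp f=\sup_J|\sum_{j\ge J}\sha_jf|_X$.
\end{df}

\begin{thm}\label{shift}
In every lattice,
\[
\|\sha^\sharp f\|_{L^p}\le CM\sup_j\|\Phi^j\|_1\,\|f\|.
\]
If $\Phi^j=\theta_j\Phi$ with scalars $|\theta_j|\le1$, then
\[
\|\sha^\sharp f\|_{L^p}\le CM\|\Phi\|_\op\|f\|.
\]
\end{thm}

\begin{proof}
We may assume that $f$ has compact support. Split the indices $j$ into residue classes modulo $\ell$. There are at most $CM$ classes, so it suffices to prove the estimates without the factor $M$ when $j$ runs over one class.

Since $\int\Phi^j=0$, we have $C_j\E_j^+=\E_j^+C_j=0$. For $Q\in\cQ_j$ put
\[
f_Q=\1_Q(\E_j^--\E_j^+)f,\qquad g_Q=\E_j^-C_jf_Q .
\]
Then $\sha_jf=\sum_{Q\in\cQ_j}g_Q$. Both $f_Q$ and $g_Q$ are supported on $Q$, have integral zero, and are constant on the small boxes of level $j$, hence on the boxes of $\cQ_{j-\ell}$. In particular $\sum_{j\ge J}\sha_jf=\E_J^-\sha f$ for $J$ in our class. By Doob's inequality it remains to estimate $\|\sha f\|$.

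Below we sum only over those $j$ for which $\Phi^j\ne0$. Let $F$ and $G$ be the decoupled functions of Theorem \ref{dec} for the families $(f_Q)$ and $(g_Q)$. The functions $(\E_j^--\E_j^+)f$ form part of a martingale difference sequence of $f$. So the UMD property and Theorem \ref{dec} give
\[
\|F\|\le C\|f\|,\qquad \|\sha f\|\le C\|G\|.
\]
The function $G$ is a conditional expectation of
\[
G'=\sum_j\sum_{Q\in\cQ_j}\epsilon_Q\1_Q(x)\int\Phi^j(v)f_Q(y_Q\ominus\delta_jv)\,dv ;
\]
one conditions on $x$, $\epsilon$ and the small boxes containing the points $y_Q$. Thus $\|G\|\le\|G'\|$.

Let $A=\sup_j\|\Phi^j\|_1$. Choose independent random vectors $v_j$ with densities $|\Phi^j|/\|\Phi^j\|_1$. Then $G'$ is the expectation, with respect to the $v_j$, of
\[
\sum_j\|\Phi^j\|_1\frac{\Phi^j(v_j)}{|\Phi^j(v_j)|}\sum_{Q\in\cQ_j}\epsilon_Q\1_Q(x)f_Q(y_Q\ominus\delta_jv_j).
\]
Translations of the tori preserve measure. By Kahane's contraction principle, $\|G'\|\le2A\|F\|$, which is the first estimate.

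If $\Phi^j=\theta_j\Phi$, the contraction principle removes the $\theta_j$ at the cost of a factor $2$. What is left is $\int\Phi(v)U(v)F\,dv$, where $U(v)$ is induced by the map $y_Q\mapsto y_Q\ominus\delta_jv$, applied to all $j$ and all $Q\in\cQ_j$ at once. This is a measure preserving action of $\R^n$. By Lemma \ref{transf}, $\|G'\|\le2\|\Phi\|_\op\|F\|$.
\end{proof}

\section{Convolutions and random lattices}\label{s:rep}

For an integer $N\ge1$ and $A>0$, let $\cK_N(A)$ be the class of functions $\Phi$ supported in $[-2^N,2^N]^n$ such that
\[
\int\Phi=0,\qquad\|\Phi\|_1\le A,\qquad\|\Phi-\tau_h\Phi\|_1\le2^NA|h|\quad(h\in\R^n).
\]
The next theorem is our substitute for almost orthogonality.

\begin{thm}\label{multi}
Let $\Phi^j\in\cK_N(A)$, only finitely many of them nonzero. Then
\begin{equation}\label{crude}
\cN(\delta_j\Phi^j)\le CNA .
\end{equation}
If $\Phi\in\cK_N(A)$ and $(\theta_j)$ is a finitely supported sequence with $|\theta_j|\le1$, then
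\begin{equation}\label{fine}
\cN(\theta_j\delta_j\Phi)\le CN\bigl(\|\Phi\|_\op+2^{-N}A\bigr).
\end{equation}
\end{thm}

\subsection{Averaging one shift}

\begin{lm}\label{avg}
There is an integer $c_0=c_0(n)\ge2$ with the following property. Let $\Phi^j\in\cK_N(A)$, and let $\sha^\om$ be the shift of complexity $M=c_0N$ with these symbols. Then
\[
(\delta_j\Phi^j)*f=\bE_\om\sha_j^\om f+(\delta_j\Psi^j)*f,\qquad\text{where }\ \Psi^j\in\cK_{2M}(2^{-N}A).
\]
\end{lm}

\begin{proof}
Fix $j$, drop it from the notation, and rescale by $\delta_{-j}$. The big boxes now have sides in $(2^{M-1},2^M]$, and the small boxes have sides in $(2^{-M-1},2^{-M}]$. In this proof $C$ depends only on $n$.

Let $s(x,y)$ be the kernel of $\sha_j$ in the standard lattice, and let $Q$ be a big box. If $y\in Q$ lies in the small box $I$, then $s(\cdot,y)=\E_j^-C_j(\1_I/|I|)$. This function is supported on $Q$, has integral zero and $L^1$ norm at most $A$, and is constant on small boxes. Hence
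\begin{equation}\label{step}
\|s(\cdot,y)-\tau_hs(\cdot,y)\|_1\le C2^MA|h| .
\end{equation}

Suppose that the distance from $y$ to $\partial Q$ exceeds $2^N+1$. Then the periodization has no effect, and $C_j(\1_I/|I|)=\Phi*(\1_I/|I|)$. This differs from $\tau_y\Phi$ by at most $C2^{N-M}A$ in $L^1$, and so does $\E_j^-\tau_y\Phi$. Therefore
\[
\|s(\cdot,y)-\tau_y\Phi\|_1\le C2^{N-M}A .
\]
The remaining points $y$ occupy a fraction at most $C2^{N-M}$ of $Q$, and for them the left side is at most $2A$.

The random lattice is a uniform translate of the standard one. So $\bE_\om\sha_j^\om$ is the convolution with
\[
\Xi(x)=\frac1{|Q|}\int_Qs(x+y,y)\,dy .
\]
The function $\Psi=\Phi-\Xi$ is supported in $[-2^M,2^M]^n$ and has integral zero. By the above and \eqref{step},
\[
\|\Psi\|_1\le C2^{N-M}A,\qquad\|\Psi-\tau_h\Psi\|_1\le C2^MA|h| .
\]
If $2^{c_0-2}\ge C$, then $C\le 2^{M-2N}$, and $\Psi\in\cK_{2M}(2^{-N}A)$.
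\end{proof}

\subsection{Proof of Theorem \ref{multi}}
Put $N_l=(2c_0)^lN$, $A_0=A$ and $A_{l+1}=2^{-N_l}A_l$. Apply Lemma \ref{avg} to the $\Phi^j$, then to the $\Psi^j$, and so on. Since $A_l\to0$, we obtain the representation
\[
(\delta_j\Phi^j)*f=\sum_{l\ge0}\bE_\om\sha_j^{\om,l}f .
\]
Here $\sha^{\om,l}$ has complexity $c_0N_l$ and symbols of $L^1$ norm at most $A_l$, and the symbols of $\sha^{\om,0}$ are the $\Phi^j$. By the first estimate of Theorem \ref{shift}, the terms with $l\ge1$ contribute to $\cN$ at most
\[
C\sum_{l\ge1}N_lA_l\le CN2^{-N}A .
\]
Applying the first or the second estimate of Theorem \ref{shift} to the term $l=0$ gives \eqref{crude} or \eqref{fine}, respectively. \qed

\section{A smoothing estimate in spaces of nontrivial type}

In this section $X$ is only assumed to have nontrivial (Rademacher) type, as every UMD space does. We write $\gamma_*\psi$ for the image of the measure $\psi(t)\,dt$ under $\gamma$.

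\begin{thm}\label{smooth}
Let $E\subset[-B,B]^m$ be compact. Let $\gamma\colon\R^m\to\R^n$ have continuous derivatives of orders $1,\dots,D+1$ bounded by $B$, and suppose that for some $\kappa>0$
\begin{equation}\label{type}
\max_{1\le|\alpha|\le D}|\xi\cdot\partial^\alpha\gamma(t)|\ge\kappa|\xi|,\qquad t\in E,\ \xi\in\R^n .
\end{equation}
Let $\psi$ be supported in $E$, with $|\psi|\le1$ and $\|\psi-\tau_h\psi\|_1\le B|h|^\eta$ for all $h\in\R^m$. Then $\mu=\gamma_*\psi$ satisfies
\[
\|\mu-\tau_h\mu\|_\op\le C|h|^c,\qquad h\in\R^n,
\]
where $C$ and $c\in(0,1]$ depend only on $X,p,m,n,B,D,\kappa,\eta$.
\end{thm}

It is enough to consider $X$-valued Schwartz functions $f$, for which all identities between multipliers below can be checked pointwise on the Fourier side. The exponent $c>0$ may change from line to line.

Fix $\chi\in C_c^\infty(\R)$ with $\chi=1$ on $[-1,1]$ and support in $[-2,2]$. Write $\chi(s)=\int\zeta(r)e^{-irs}dr$, so that $\zeta$ is a Schwartz function with $\int\zeta=1$. For $v\in\R^n$ put
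\[
P[v]f=\int\zeta(r)\tau_{rv}f\,dr .
\]
This is the Fourier multiplier $\chi(v\cdot\xi)$. The operators $P[v]$ commute and have norm at most $\|\zeta\|_1$.

\subsection{Averages along a pencil of lines}
The space $Y=L^p(\R^n;X)$ has nontrivial type. By Bourgain's theorem \cite{B82,B88}, there is $q\in[2,\infty)$ such that the Fourier transform is bounded from $L^{q'}(\R;Y)$ to $L^q(\R;Y)$. Let $W_{u,t}$ be the multiplier $\chi((u\cdot\xi+t)/3)$. The Fourier transform of $r\mapsto\zeta(r)\tau_{ru/3}f$ at the point $t/3$ is $W_{u,t}f$. Hence
\begin{equation}\label{HY}
\Bigl(\int_\R\|W_{u,t}f\|^q\,dt\Bigr)^{1/q}\le C\|f\|,\qquad u\in\R^n .
\end{equation}

\begin{lm}\label{pencil}
For all $u,v\in\R^n$ and $\La\ge1$,
\[
\int_0^1\bigl\|P[u+tv](I-P[v/\La])f\bigr\|\,dt\le C\La^{-c}\|f\| ,
\]
where $C$ and $c>0$ do not depend on $u$, $v$, $\La$.
\end{lm}

\begin{proof}
Let $\ep\in(0,1/2]$, to be fixed in a moment. Let $\beta(L)$ be the best constant in
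\[
\frac1L\int_0^L\|P[u+tv]f\|\,dt\le\beta(L)\|f\|
\]
over all $u,v$ and all $f$ with $\widehat f$ supported in $\{|v\cdot\xi-1|\le\ep\}$. Then $\beta(L)\le\|\zeta\|_1$. Since $u$ is arbitrary, $[0,L]$ may be replaced by any interval of length $L$. Let $u,v,f$ be as in this definition.

\emph{A fixed gain.} If $0\le t\le1/\ep$, then $|u\cdot\xi+t|\le3$ on the support of $\chi((u+tv)\cdot\xi)\widehat f(\xi)$. So $P[u+tv]f=P[u+tv]W_{u,t}f$. By \eqref{HY} and H\"older's inequality, $\beta(1/\ep)\le C\ep^{1/q}$ with $C$ independent of $\ep$. Fix $\ep$ so that $\beta(1/\ep)\le1/4$.

\emph{Iteration.} Let $L\ge1$ and $t_0\le t\le t_0+L$. On the support of $\chi((u+tv)\cdot\xi)\widehat f(\xi)$ we have $|(u+t_0v)\cdot\xi|\le2+2L\le4L$. Therefore
\[
P[u+tv]f=P[u+tv]g_{t_0},\qquad g_{t_0}=P\Bigl[\frac u{4L}+\frac{t_0}{4L}v\Bigr]f .
\]
The function $g_{t_0}$ satisfies the same support condition as $f$, so
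\[
\frac1L\int_{t_0}^{t_0+L}\|P[u+tv]f\|\,dt\le\beta(L)\|g_{t_0}\| .
\]
Put $\Theta=4/\ep-1$ and integrate over $t_0\in[-L,\Theta L]$. Then $t_0/(4L)$ runs over an interval of length $1/\ep$, and we get
\[
\int_0^{\Theta L}\|P[u+tv]f\|\,dt\le(\Theta+1)L\,\beta(L)\beta(1/\ep)\|f\| .
\]
Thus $\beta(\Theta L)\le\beta(L)/2$ for $L\ge1$, and so $\beta(L)\le CL^{-c}$ for $L\ge1$.

\emph{General $f$.} The function $\chi(s/2)-\chi(s)$ is supported in $1\le|s|\le4$. Write it as a finite sum of smooth functions $\vartheta_i$ supported in $\{|s/s_i-1|\le\ep\}$, where $1\le|s_i|\le4$. Let $f_{l,i}$ be obtained from $f$ by the multiplier $\vartheta_i(2^{-l}v\cdot\xi/\La)$. Then
\[
(I-P[v/\La])f=\sum_{l\ge0}\sum_if_{l,i},\qquad\|f_{l,i}\|\le C\|f\| .
\]
The function $f_{l,i}$ satisfies the support condition for the vector $v'=v/(2^l\La s_i)$. Also $u+tv=u+t'v'$, where $t'$ runs over an interval of length $2^l\La|s_i|$ as $t$ runs over $[0,1]$. Hence
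\[
\int_0^1\|P[u+tv]f_{l,i}\|\,dt\le C(2^l\La)^{-c}\|f\| ,
\]
and it remains to sum over $l$ and $i$.
\end{proof}

\subsection{Curved families of directions}
If $\widehat f$ is supported in $\{|\xi|\le\la\}$, Bernstein's inequality gives
\begin{equation}\label{bern}
\|\tau_uf-\tau_{u'}f\|+\|P[u]f-P[u']f\|\le C\la|u-u'|\,\|f\| .
\end{equation}

\begin{lm}\label{curved}
Let $v\colon\R^m\to\R^n$ have first and second derivatives bounded by $B$. Let $\widehat f$ be supported in $\{|\xi|\le\la\}$. Then for $\La\ge1$ and $1\le i\le m$,
\[
\int_{[-B,B]^m}\Bigl\|P\Bigl[\frac{\La v(t)}\la\Bigr]\Bigl(I-P\Bigl[\frac{\La^{1/4}\partial_iv(t)}\la\Bigr]\Bigr)f\Bigr\|\,dt\le C\La^{-c}\|f\| .
\]
\end{lm}

\begin{proof}
Fix all variables except $t_i$, and cover the range of $t_i$ by at most $C/s$ intervals of length $s=\La^{-2/3}$. On one of them write $t=t^0+\sigma se_i$, $0\le\sigma\le1$. Replace $v(t)$ by $v(t^0)+\sigma s\,\partial_iv(t^0)$ in the first factor, and $\partial_iv(t)$ by $\partial_iv(t^0)$ in the second. By \eqref{bern} the integrand changes by at most
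\[
C(\La s^2+\La^{1/4}s)\|f\|\le C\La^{-1/3}\|f\|.
\]
Now apply Lemma \ref{pencil} in the variable $\sigma$, with the vectors $\La v(t^0)/\la$ and $\La^{1/3}\partial_iv(t^0)/\la$, and with $\La^{1/12}$ in place of $\La$. It bounds the mean over the interval by $C\La^{-c}\|f\|$.
\end{proof}

\subsection{Proof of Theorem \ref{smooth}}
Let $\la\ge1$ and let $\widehat f$ be supported in $\{\la/4\le|\xi|\le\la\}$. We claim that
\begin{equation}\label{annulus}
\|\mu*f\|\le C\la^{-c}\|f\| .
\end{equation}
We may assume that $\la$ is large. Put $\La_1=\la^{1/3}$, $\La_{l+1}=\La_l^{1/4}$, and
\[
P_\alpha(t)=P\bigl[\La_{|\alpha|}\partial^\alpha\gamma(t)/\la\bigr],\qquad1\le|\alpha|\le D .
\]

Let $s=\La_1/\la=\la^{-2/3}$. Then
\[
\tau_{\gamma(t)}\prod_{|\alpha|=1}P_\alpha(t)f=\int_{\R^m}\zeta(r_1)\cdots\zeta(r_m)\,\tau_{\gamma(t)+s\sum_ir_i\partial_i\gamma(t)}f\,dr .
\]
By Taylor's formula and \eqref{bern}, replacing the translation vector by $\gamma(t+sr)$ produces an error of at most $C\la s^2\|f\|=C\la^{-1/3}\|f\|$. Next,
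\[
\Bigl\|\int\psi(t)\tau_{\gamma(t+sr)}f\,dt-\mu*f\Bigr\|\le\|\tau_{sr}\psi-\psi\|_1\|f\|\le B|sr|^\eta\|f\| .
\]
Combining these facts, we obtain
\[
\|\mu*f\|\le\int_E\Bigl\|\prod_{|\alpha|=1}P_\alpha(t)f\Bigr\|\,dt+C\la^{-c}\|f\| .
\]

Now insert into the product the factors $P_\alpha(t)$, $2\le|\alpha|\le D$, one at a time and in order of nondecreasing $|\alpha|$. When $P_\alpha(t)$ is inserted, the product already contains $P_{\alpha-e_i}(t)$ for some $i$. So the integrand changes by at most $C\|P_{\alpha-e_i}(t)(I-P_\alpha(t))f\|$. By Lemma \ref{curved} with $v=\partial^{\alpha-e_i}\gamma$ and $\La=\La_{|\alpha|-1}$, the integral of this error is at most $C\la^{-c}\|f\|$. Once all factors are inserted, the integrand vanishes. Indeed, by \eqref{type}, for $t\in E$ and $|\xi|\ge\la/4$ some $\alpha$ satisfies
\[
\La_{|\alpha|}|\xi\cdot\partial^\alpha\gamma(t)|/\la\ge\kappa\La_D/4>2 .
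\]
This proves \eqref{annulus}.

For general $f$ take a smooth decomposition $f=\sum_{l\ge0}f_l$ with $\|f_l\|\le C\|f\|$, where $\widehat f_0$ is supported in $\{|\xi|\le1\}$ and $\widehat f_l$ in $\{2^{l-2}\le|\xi|\le2^l\}$ for $l\ge1$. By \eqref{bern} and \eqref{annulus},
\[
\|(\mu-\tau_h\mu)*f_l\|\le C\min(2^l|h|,2^{-cl})\|f\| .
\]
Summation over $l$ finishes the proof. \qed

\section{Proof of Theorem \ref{main}}

Let $\mathbb A=\{t\in\R^m:1<|t|\le2\}$. Call $\psi$ \emph{admissible} if it vanishes off $\mathbb A$, $|\psi|\le1$, and $\|\psi-\tau_h\psi\|_1\le B|h|^\eta$ for all $h$. We fix $B=B(m)$ so large that $\1_{\mathbb A}$ and all the functions
\[
K^j(t)=2^{jm}K(2^jt)\1_{\mathbb A}(t),\qquad j\in\Z,
\]
are admissible. Note that $\int K^j=0$.

Fix a nonnegative $\varphi\in C_c^\infty(\R^n)$ with integral one, and put $\varphi_k(x)=2^{kn}\varphi(2^kx)$. Averaging in $h$, we see that under the hypotheses of Theorem \ref{smooth}
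\begin{equation}\label{moll}
\|\mu-\mu*\varphi_k\|_\op\le C2^{-ck},\qquad k\ge0 .
\end{equation}
When $\gamma$ is smooth only near $E$, we multiply it by a cutoff before applying that theorem.

\subsection{Homogeneous maps}
Let $\gamma$ be as in (b). By compactness, \eqref{type} holds on $E=\{1/2\le|t|\le3\}$ for some $D$ and $\kappa$. By homogeneity,
\[
T_{2^j,2^{j+1}}f=\delta_j(\gamma_*K^j)*f .
\]

\begin{lm}\label{high}
Let $\psi^j$ be admissible, only finitely many of them nonzero, and let $\mu^j=\gamma_*\psi^j$. Then $\cN(\delta_j(\mu^j-\mu^j*\varphi_0))\le C$.
\end{lm}

\begin{proof}
Put $\rho_k=\varphi_k-\varphi_{k-1}$. By \eqref{moll}, $\mu^j-\mu^j*\varphi_0=\sum_{k\ge1}\mu^j*\rho_k$, with convergence in $\|\cdot\|_\op$. There is $k_0=k_0(\gamma,\varphi)$ such that
\[
(\gamma_*\psi)*\rho_k\in\cK_{k+k_0}(2\|\psi\|_1)
\]
for every $k\ge1$ and every integrable $\psi$ supported in $E$.

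Fix $k$. Divide $\R^m$ into cubes $I$ of side $s=2^{-ck/(m+1)}/(2\sqrt m)$, where $c$ is the exponent in \eqref{moll}. At most $Cs^{-m}$ of them meet $\mathbb A$, and these lie in $E$. If $\theta_{j,I}$ is the mean of $\psi^j$ over $I$, then
\[
\psi^j=\sum_I\theta_{j,I}\1_I+r^j,\qquad|\theta_{j,I}|\le1,\qquad\|r^j\|_1\le Cs^\eta .
\]
We apply \eqref{crude} to the functions $(\gamma_*r^j)*\rho_k$. For each $I$ we apply \eqref{fine} to $\Phi=(\gamma_*\1_I)*\rho_k$. The functions $\1_I$ satisfy the hypotheses of Theorem \ref{smooth} uniformly, so $\|\Phi\|_\op\le C2^{-ck}$ by \eqref{moll}. Altogether
\[
\cN\bigl(\delta_j(\mu^j*\rho_k)\bigr)\le Ck\bigl(s^\eta+s^{-m}2^{-ck}\bigr)\le Ck\,2^{-c\eta k/(m+1)} ,
\]
which is summable in $k$.
\end{proof}

Take $\psi^j=K^j$ for $|j|\le J$ and $\psi^j=0$ otherwise. Since $\int K^j=0$, the functions $\mu^j*\varphi_0$ belong to $\cK_{k_1}(C)$ for a fixed $k_1$. So \eqref{crude} and Lemma \ref{high} give $\cN(\delta_j\mu^j)\le C$. Letting $J\to\infty$, we obtain the required bound for the supremum over $r,R\in\{2^j:j\in\Z\}$.

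A general $T_{r,R}f$ differs from such a truncation, or from zero, by at most two pieces. Each piece is dominated pointwise by $\sup_j(\delta_j\nu)*|f|_X$, where $\nu=\gamma_*\1_{\mathbb A}$. For scalar $g\ge0$,
\begin{equation}\label{max}
\sup_j(\delta_j\nu)*g\le\sup_j|\delta_j(\nu-\nu*\varphi_0)*g|+\sup_j\delta_j(\nu*\varphi_0)*g .
\end{equation}
The first term is bounded on $L^p$ by Lemma \ref{high} with $X=\mathbb C$, since each summand is a difference of two partial sums. The second is dominated by the strong maximal function. This proves (b).

\subsection{Polynomial maps}
We use the standard lifting, see \cite[Chapter XI]{St}. The map $\Gamma(t)=(t^\alpha)_{1\le|\alpha|\le D}$ is homogeneous with exponents $|\alpha|$. It is of finite type everywhere: if $\xi$ is orthogonal to all derivatives of $\Gamma$ at a point, then the polynomial $\xi\cdot\Gamma$ is constant, so $\xi=0$. Thus (b) applies to $\Gamma$.

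Any polynomial map of degree at most $D$ has the form $\gamma=\gamma(0)+L\Gamma$ with $L$ linear, and the constant term only translates $T^\sharp f$. Apply Lemma \ref{transf} to the group $U(v)=\tau_{Lv}$ and to finitely many truncations, and pass to the limit. This proves (a), with a constant independent of $L$ and $n$.

\subsection{Maps of finite type}
Let $\gamma$ be as in (c). We may assume $\gamma(0)=0$. Choose $D$ so that the Taylor polynomial of degree $D$ at $0$ is $L\Gamma$ with $L$ surjective, and let $L'$ be a right inverse of $L$. Then $\gamma=L\widetilde\gamma$, where
\[
\widetilde\gamma=\Gamma+L'(\gamma-L\Gamma)=\Gamma+O(|t|^{D+1}).
\]
By Lemma \ref{transf} it suffices to treat $\widetilde\gamma$.

Let $\delta_j$ be the dilations of $\Gamma$, and put $\gamma^j(t)=\delta_{-j}\widetilde\gamma(2^jt)$. For $j\le-2$ the maps $\gamma^j$ and $\Gamma$ differ by at most $C2^j$ in $C^{D+1}(\{|t|\le3\})$. So there is $j_0<0$ such that Theorem \ref{smooth} applies to $\gamma^j$ uniformly in $j\le j_0$. For admissible $\psi$ and $j\le j_0$, \eqref{moll} gives
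\[
\|\gamma^j_*\psi-\Gamma_*\psi\|_\op\le C2^{-ck}+\|(\gamma^j_*\psi-\Gamma_*\psi)*\varphi_k\|_1\le C2^{-ck}+C2^{j+k}.
\]
With $k=\lfloor|j|/2\rfloor$ the right side is summable over $j\le j_0$. Taking $\psi=K^j$, we see that the dyadic truncations for $\widetilde\gamma$ and for $\Gamma$ differ by terms with summable norms. Taking $\psi=\1_{\mathbb A}$ and $X=\mathbb C$, we get the same conclusion for the maximal function in \eqref{max}. Finally, the part $2^{j_0}<|t|\le1$ is dominated by the convolution of $|f|_X$ with a finite measure. This proves (c), and Theorem \ref{main} with it. \qed

\section{Circular means on the sphere}\label{s:sphere}

For $f$ on the sphere $S^2$, let $T_\theta f(x)$ be the mean of $f$ over the circle $\{y:x\cdot y=\sin\theta\}$. The estimate below is the analytic input in de la Salle's work \cite{S} on Lafforgue's strong Banach property (T) for $\mathrm{SL}_3(\R)$. There it is obtained for interpolation spaces between an arbitrary space and one with sufficiently good type and cotype. We prove only the estimate, and do not pursue its consequences here.

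\begin{thm}\label{sphere}
If $X$ has nontrivial type, there are $C,c>0$ such that $\|T_\theta-T_0\|\le C|\theta|^c$ on $L^2(S^2;X)$ for $|\theta|\le1$.
\end{thm}

\begin{proof}
Let $\pi$ be the right regular representation of $\mathrm{SO}(3)$ on $Y=L^2(\mathrm{SO}(3);X)$, and let $d$ be a bi-invariant Riemannian distance. For $v\in\R^3$ write $\pi(v)=\pi(\exp v)$, where $\exp v$ is the rotation about $v$ through the angle $|v|$. In this proof $P[v]=\int\zeta(r)\pi(rv)\,dr$. For a unit vector $a$ let $E_a$ be the average of $\pi(ta)$ over $0\le t\le2\pi$.

Identify $L^2(S^2;X)$ with the range of $E_a$ by $F(g)=f(ga)$. Then $T_\theta=E_a\pi(g_\theta)E_a$, where $g_\theta$ is the rotation through $\pi/2-\theta$ about a fixed axis orthogonal to $a$. Hence $T_\theta=\pi(g_\theta)E_bE_a$, where $b=g_\theta^{-1}a$ satisfies $|a\times b|\ge1/2$.

Let $H_k$ be the average of $\pi$ against a conjugation invariant probability density, supported within $2^{-k}$ of the identity, whose gradient has $L^1$ norm at most $C2^k$. These operators commute with $\pi$, and $I=H_0^2+\sum_{k\ge1}(H_k^2-H_{k-1}^2)$ strongly. We have $\|(T_\theta-T_0)H_k^2\|\le C2^k|\theta|$. So it suffices to show that
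\[
\|E_bE_a(H_k^2-H_{k-1}^2)\|\le C2^{-ck}.
\]

Put $\la=2^k$ and $F=(H_k+H_{k-1})E_aF_0$, where $\|F_0\|\le1$. Then $F$ is fixed by $\pi(ta)$, and
\begin{equation}\label{lip}
\|\pi(g)F-\pi(g')F\|\le C\la\,d(g,g') .
\end{equation}
The same bound holds for $P[v]F$ and $P[v]P[v']F$. Let
\[
\La=\la^{1/6},\qquad u=\La b/\la,\qquad v=\La^{1/3}(a\times b)/\la,\qquad w=v/\La^{1/12}.
\]
We claim that
\begin{equation}\label{claim}
\|P[u](I-P[w])F\|\le C\la^{-c} .
\end{equation}

Since $F$ is fixed by $\pi(ta)$, the left side does not change if $u$ and $w$ are both rotated about $a$ through the angle $t$. Take $t=\sigma\La^{-2/3}$, $0\le\sigma\le1$. The rotated vectors are $u+\sigma v$ and $w$, up to errors $O(\La^{-1/3}/\la)$. By \eqref{lip}, it remains to estimate $\int_0^1\|P[u+\sigma v](I-P[w])F\|\,d\sigma$.

Let $\nu_\sigma$ be the measure on $\R^3$ with Fourier transform $\chi((u+\sigma v)\cdot\xi)(1-\chi(w\cdot\xi))$. It has bounded total variation, and $\int|y|\,d|\nu_\sigma|(y)\le C\La/\la$. From \eqref{lip} and the inequality $d(\exp x\exp y,\exp(x+y))\le C|x||y|$ we get
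\[
P[u+\sigma v](I-P[w])F=Z_\sigma+O(\La^2/\la),\qquad Z_\sigma=\int\pi(y)F\,d\nu_\sigma(y).
\]
Let $\rho=\la^{-2/3}$ and $G(x)=\1_{\{|x|\le\rho\}}\pi(-x)F$. For $|x|\le\rho/2$, the same two facts and Chebyshev's inequality give
\[
\nu_\sigma*G(x)=\pi(-x)Z_\sigma+O\bigl(\rho\La+\La/(\la\rho)\bigr)=\pi(-x)Z_\sigma+O(\la^{-1/6}).
\]
The space $Y$ has nontrivial type. So Lemma \ref{pencil}, applied to $G\in L^2(\R^3;Y)$, yields $\int_0^1\|Z_\sigma\|\,d\sigma\le C\la^{-c}$. This proves \eqref{claim}.

Let $F'=P[u]P[w]F$. Since $E_bP[u]=E_b$, \eqref{claim} gives $\|E_b(F-F')\|\le C\la^{-c}$. Let $|t|\le C/\la$. By \eqref{lip}, commuting a rotation through an angle $O(1/\la)$ past $P[u]$ or $P[w]$ costs $O(\La/\la)$. Since $\zeta'$ is integrable,
\[
\|(\pi(tb)-I)P[u]\|\le C\La^{-1},\qquad\|(\pi(t\,a\times b)-I)P[w]\|\le C\La^{-1/4},
\]
while $\pi(ta)F=F$. Thus each of $\pi(ta)$, $\pi(tb)$, $\pi(t\,a\times b)$ moves $F'$ by at most $C\La^{-1/4}$. For large $\la$, every element within $2/\la$ of the identity is a product of three such rotations, because $a$, $b$, $a\times b$ form a uniformly nondegenerate basis. Hence $\|(H_k-H_{k-1})F'\|\le C\La^{-1/4}$, and
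\[
\|E_bE_a(H_k^2-H_{k-1}^2)F_0\|=\|(H_k-H_{k-1})E_bF\|\le C\la^{-c}.\qedhere
\]
\end{proof}

\end{document}
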